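# Hardness up to the Kesten–Stigum threshold in the dense stochastic block model, by reduction from Gaussian mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Decelle et al. predicted that no efficient algorithm detects communities in the symmetric stochastic block model below the Kesten–Stigum (KS) threshold $\mathrm{SNR}=1$. Abbe and Sandon proved that this threshold is attained efficiently and crossed inefficiently, and left the hardness statement open. This paper gives an average-case reduction that reaches the exact threshold in the dense regime, for the random model itself.

The source problem is to learn a mixture of well-separated Gaussians in $\mathbb R^m$ with a common unknown covariance. We show that a polynomial-time detection algorithm at edge density $1/2$, for any fixed number of communities and any fixed $\mathrm{SNR}<1$, would learn such a mixture from $o(m^{3/2})$ samples, below the conjectured limit for efficient algorithms. With Gaussian edge weights, it would learn the mixture from any superlinear number of samples. The latter holds for the spiked Wigner model with any bounded isotropic prior. A hypothesis that concedes a polynomial factor therefore determines the exact constant in the computational threshold. The bounded-degree conjecture remains open.

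## 1 Introduction

In the symmetric stochastic block model (SBM), each of $n$ vertices receives an independent uniform label in $[k]$. Two vertices are joined with probability $a/n$ if their labels agree and $b/n$ otherwise. Put
$$d=\frac{a+(k-1)b}{k},\qquad \mathrm{SNR}=\frac{(a-b)^2}{k^2d\,(1-d/n)} .$$
For $d=o(n)$ this is asymptotically the ratio used by Abbe and Sandon [AS15]. The factor $1-d/n$ is the correction needed in dense graphs.

At bounded degree, [AS15] proves that detection is efficient for every $k$ when $\mathrm{SNR}>1$, and that for $k\ge4$ it can be done inefficiently at some $\mathrm{SNR}<1$. The remaining part of the picture drawn by Decelle et al. [DKMZ11] is Conjecture 2 of [AS15]. The same prediction is made for dense graphs and Gaussian weights in [LKZ15].

**Conjecture 1.** *For fixed $k$ and fixed $\mathrm{SNR}<1$, no polynomial-time algorithm detects communities.*

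An unconditional proof would separate P from NP, so the realistic goal is a reduction, as suggested in [AS15]. The difficulty is that the conjecture is sharp. Hardness assumptions usually specify only an order of magnitude, and reductions usually lose further factors. Here hardness must hold at $\mathrm{SNR}=0.99$ although the problem is easy at $1.01$. This paper constructs a reduction with that precision in the dense regime.

### 1.1 Our results

The source problem is a mixture of Gaussians in $\mathbb R^m$ whose first two moments equal those of $N(0,I_m)$. Statistically it requires about $m$ samples. Efficient algorithms are believed to need order $m^{3/2}$.

1. If the mixture is hard with $o(m^{3/2})$ samples, then Conjecture 1 holds at edge density $1/2$, both for $a>b$ and for $a<b$ (Theorem 1).
2. If the mixture is hard with some superlinear number of samples, for instance $m\log\log m$, then Conjecture 1 holds for Gaussian edge weights. The statement extends to all bounded isotropic priors (Theorem 2).
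3. Under the weaker hypothesis of item 2, the unweighted SBM has an information-computation gap at every constant edge density, once $k$ is large (Corollary 2).

The reductions are unconditional, while the hardness statements rest on the stated hypotheses. They do not cover bounded degree, which is the regime of [AS15].

### 1.2 Related literature

Efficient detection above the threshold is due to [Mas14, MNS18, BLM15, AS15]. Below it, the evidence concerns restricted classes of algorithms: low-degree polynomials [HS17, BBKMW21, SW25] and local statistics relaxations [BMR21]. Ding, Hua, Slot and Steurer [DHSS25] derive hardness of recovery below KS from a form of the low-degree conjecture. That conjecture is a principle about planted problems in general, and its standard polynomial-time form has recently been refuted [Mao26]. Our hypotheses concern one specific problem.

Reductions from planted clique give hardness for sparse PCA and planted dense subgraphs [BR13, HWX15, BBH18, BB19]. Bresler and Harbuzova [BH25] reduce spiked covariance to spiked Wigner models. These works identify the order of magnitude of a threshold. We know of no published reduction that gives the constant in Conjecture 1.

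Several ingredients are borrowed. Bandeira, Kunisky and Wein [BKW20] plant a subspace in a Gaussian matrix by a rotation, in order to study certification. The density on subspaces that we use is the matrix angular central Gaussian law [Chi03]. Replacing entries one at a time while matching moments follows Lindeberg and Tao and Vu [TV11], and our algorithmic version resembles annealed importance sampling [Nea01].

### 1.3 Related models

The source problem is also studied as non-Gaussian component analysis and as finding a planted vector in a random subspace. For problems of this type, statistical query, low-degree and sum-of-squares lower bounds point to a threshold of $m^{j/2}$ samples, where $j$ is the first moment that differs from the Gaussian one [DKS17, DH24, DKPP24]. The case $j=4$ is treated in [DDW21, MW21]. Lattice reduction beats these bounds when the noise is exponentially small [ZSWB22, DK22]. We therefore keep inverse-polynomial noise in the model.

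## 2 Results

A *prior* is a probability law $\pi$ on $\mathbb R^r$ with bounded support, mean zero and covariance $I_r$. The matrix $X\in\mathbb R^{n\times r}$ has independent rows $x_1,\dots,x_n$ drawn from $\pi$. A GOE matrix is symmetric, with independent $N(0,1)$ entries above the diagonal and $N(0,2)$ entries on it.

**Definition 1.** In $\mathrm{SBM}(n,\pi,p,\lambda)$, each pair $\{s,t\}$ is independently an edge with probability
$$p+\lambda\sqrt{p(1-p)/n}\;\langle x_s,x_t\rangle .$$
In $\mathrm{Wig}(n,\pi,\lambda)$ one observes $\lambda XX^\top/\sqrt n+W$, with $W$ a GOE matrix. In both models $\mathrm{SNR}=\lambda^2$.

The *simplex prior* $\pi_k$ is uniform on vectors $v_1,\dots,v_k\in\mathbb R^{k-1}$ with $\langle v_i,v_j\rangle=k\mathbb 1_{i=j}-1$. It gives the symmetric SBM of the introduction, with $d=pn$ and the same SNR.

**Definition 2.** An algorithm *detects* if, for some fixed $\varepsilon>0$, it outputs with probability $1-o(1)$ a nonzero $y\in\mathbb R^n$ such that $\|X^\top y\|\ge\varepsilon\sqrt n\,\|y\|$.

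Detection in the sense of [AS15] outputs a vertex set whose densities in two communities differ by a constant. Its indicator $y$ satisfies Definition 2. Indeed, if the set has $n_i$ vertices in community $i$, then $\|X^\top y\|^2\ge\frac k2(n_i-n_j)^2$ for all $i,j$.

**Definition 3.** Let $\sigma=m^{-3/4}$, and let $V\in\mathbb R^{m\times r}$ be a hidden, uniformly random matrix with orthonormal columns. A sample from $\mathrm{Mix}(m,\pi)$ is
$$V\big(\sqrt{1-\sigma^2}\,x+\sigma\zeta\big)+(I-VV^\top)w,$$
where $x\sim\pi$, $\zeta\sim N(0,I_r)$ and $w\sim N(0,I_m)$ are independent. An algorithm *learns* the mixture if, for some fixed $c>0$, it outputs with probability $1-o(1)$ a unit vector $v$ with $\|V^\top v\|\ge c$.

For $\pi=\pi_k$ this is a mixture of $k$ Gaussians with a common unknown covariance. We consider two hypotheses on $\pi$.

- $(\mathrm H_{3/2})$ For every sequence $N=o(m^{3/2})$, no polynomial-time algorithm learns $\mathrm{Mix}(m,\pi)$ from $N$ samples.
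- $(\mathrm H_1)$ For some sequence $N$ with $N/m\to\infty$, no polynomial-time algorithm learns $\mathrm{Mix}(m,\pi)$ from $N$ samples.

For $\pi_k$ with $k\ge3$, $(\mathrm H_{3/2})$ sits at the believed exponent, as the planted clique conjecture does at $o(\sqrt n)$. For priors invariant under $x\mapsto-x$, the believed threshold is at least $m^2$, so it has polynomial slack. Hypothesis $(\mathrm H_1)$ has polynomial slack for every prior.

### 2.1 Hardness up to the KS threshold

**Theorem 1.** *Let $\pi$ be a prior and $0<|\lambda|<1$. If a polynomial-time algorithm detects in $\mathrm{SBM}(n,\pi,1/2,\lambda)$, then a polynomial-time algorithm learns $\mathrm{Mix}(m,\pi)$ from $N$ samples, for some $N=o(m^{3/2})$.*

**Corollary 1.** *If $\pi_k$ satisfies $(\mathrm H_{3/2})$, then Conjecture 1 holds for $k$ communities at average degree $n/2$.*

### 2.2 Gaussian weights and other densities

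Let $\phi$ be the standard normal density and $t_p$ its upper $p$-quantile. Put $\kappa_p=\phi(t_p)^2/(p(1-p))$, so that $\kappa_{1/2}=2/\pi\approx0.64$.

**Theorem 2.** *Let $\pi$ be a prior. Suppose that a polynomial-time algorithm detects in $\mathrm{Wig}(n,\pi,\lambda)$ for some $0<\lambda^2<1$, or in $\mathrm{SBM}(n,\pi,p,\lambda)$ for some $0<\lambda^2<\kappa_p$. Then a polynomial-time algorithm learns $\mathrm{Mix}(m,\pi)$ from $N$ samples whenever $N/m\to\infty$.*

Spectral methods detect when $\lambda^2>1$ [BGN11]. So under $(\mathrm H_1)$ the computational threshold of the spiked Wigner model is exactly $\lambda^2=1$. This includes sparse PCA with linear sparsity.

**Corollary 2.** *For each $p\in(0,1)$ there is a constant $C_p$ with the following property. If $\pi_k$ satisfies $(\mathrm H_1)$ and $C_p(\log k)/k<\mathrm{SNR}<\kappa_p$, then detection in the symmetric SBM of density $p$ is possible, but not in polynomial time.*

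### 2.3 The reduction

Take $n$ samples as the rows of $A\in\mathbb R^{n\times m}$, and let $E\subset\mathbb R^n$ be the column space of $A$. For a subspace $E$, write $U_E$ for a matrix whose columns form an orthonormal basis of it. Fix $\lambda\in(0,1)$ and set
$$\alpha=\frac mn,\qquad \delta=\frac{(1-\lambda)^2}{8},\qquad S=S(Z)=(1+\lambda^2-\alpha)I-\frac{\lambda Z}{\sqrt n}.$$
For a symmetric $Z$ with $S\succ0$, define
$$h(Z,E)=\det(S)^{(m-r)/2}\,\det(U_E^\top SU_E)^{-(n-r)/2}.$$
Let $\mathcal W$ be the set of pairs $(Z,E)$ with $\|Z\|\le(2+\delta)\sqrt n$ and $\|U_E^\top ZU_E/\sqrt n-\lambda I\|\le\delta$.

Let $\gamma=N(0,1)$, and let $\gamma_n$ be $\gamma$ conditioned on $[-\log n,\log n]$. For $\tau\in(0,1)$, let $\nu$ be the symmetric four-point law under which
$$y^2=1-\tau\ \text{ with probability }\frac{2}{2+\tau^2},\qquad y^2=1+\frac2\tau\ \text{ otherwise}.$$
Its first five moments equal those of $\gamma$, and $\mu:=\int|y|\,d\nu\to1$ as $\tau\to0$.

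1. **Plant.** Draw $Z$ with density proportional to $h(Z,E)\mathbb 1_{\mathcal W}(Z,E)$ with respect to the GOE.
2. **Round** (for Theorem 1 only). Visit the off-diagonal pairs $e$ in uniformly random order. At each one, let $H(y)$ be the value of $h(Z,E)$ when both entries at $e$ are set to $y$, and let
$$\mathfrak d_e=\int H\,d\nu-\int H\,d\gamma_n .$$
Replace these entries by an atom $y$ of $\nu$, chosen with probability proportional to $\nu(\{y\})(H(y)-\mathfrak d_e)_+$. If $S\succeq\delta I$ fails for some $|y|\le\log n$, use an arbitrary atom instead.
3. **Decode.** Run the detection algorithm on $Z$, or on a graph obtained by thresholding its entries. From its output $y$, return $A^\top y/\|A^\top y\|$.

We describe the algorithm in real arithmetic. Section 5.2 implements Plant. In Round, $\log H$ is $O(\sqrt n)$-Lipschitz and the normalizing sum is at least $\int H\,d\gamma_n$. Hence Riemann sums of polynomial size implement each step to within $n^{-4}$ in total variation.

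## 3 Proof technique

### 3.1 Hiding one spike among many

Up to small noise, $E$ is a uniformly random subspace containing the columns of $X$. The reduction does not know where they lie in $E$, so it plants a spike along every direction of $E$. Given $X$, the other $m-r$ directions are random decoys.

One random spike of strength $\lambda<1$ is statistically almost invisible. Many of them are not: they deform the spectrum and interact with the true spike. The weight $h$ cancels both effects exactly. Averaging it over the decoys leaves a function of the $r\times r$ block of $Z$ in the true directions (Lemma 1). That function is the likelihood ratio of the spiked model times a quadratic correction, and the correction is integrable when $\lambda<1$. The sharp constant thus comes from the reduction rather than from the hypothesis.

### 3.2 From weights to edges

Taking signs of Gaussian entries multiplies the SNR by $2/\pi$. To avoid this loss, Round first changes the law of the entries from $\gamma$ to $\nu$, for which taking signs costs only the factor $\mu^2$.

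Each replacement makes an error, measured by $\mathfrak d_e$. Because five moments match, its relative size is $\alpha^3$. The errors at the $\binom n2$ pairs are nearly uncorrelated, so their total has order $n\alpha^3=m^3/n^2$. This is bounded when $n$ is any fixed multiple of $m^{3/2}$.

For a small multiple the total is a large constant, so the output need not be close to the SBM in total variation. We prove that the averaged errors are asymptotically Gaussian. Their tails then give contiguity, which is enough to transfer an algorithm that succeeds with probability $1-o(1)$.

## 4 Open problems

**Bounded degree.** The inner products between samples carry a signal of relative size $m^{-1/2}$ per pair, whereas each edge of a bounded-degree SBM carries a constant signal. That case seems to need a different source problem.

**Weaker hypotheses.** It would be natural to prove Theorem 1 under $(\mathrm H_1)$, at all densities, and with constant $\sigma$. Deriving $(\mathrm H_1)$ from planted clique or from a lattice assumption would put Theorem 2 on that footing.

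**Accuracy.** Above the threshold, one would like a reduction showing that efficient algorithms cannot beat the accuracy of belief propagation.

## 5 Proofs

Throughout, $m\to\infty$, $m=o(n)$, and $n$ is large. The letter $C$ denotes constants depending only on the fixed parameters. We say that $Q_n$ is *contiguous* to $P_n$ if $P_n(\mathcal E_n)\to0$ implies $Q_n(\mathcal E_n)\to0$.

### 5.1 Preliminaries

We use three published results, besides the semicircle law and standard norm bounds for Gaussian matrices.

**Fact 1** [Chi03]. If $R\succ0$ is $N\times N$, the span of $q$ independent $N(0,R^{-1})$ vectors has density $\det(R)^{q/2}\det(U^\top RU)^{-N/2}$ with respect to the uniform law on $q$-dimensional subspaces. Here $U$ is an orthonormal basis of the subspace.

**Fact 2** [KY13]. Let $W$ be symmetric with independent centered entries on and above the diagonal. Assume that they have variance $1$ off the diagonal, variance $2$ on it, and uniformly subexponential tails. If $\Pi$ is a deterministic projection of rank $r$, and $\lambda\in(0,1)$ and $\varepsilon>0$ are fixed, then $\|\lambda\Pi+W/\sqrt n\|\le2+\varepsilon$ with probability $1-n^{-\omega(1)}$.

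**Fact 3** [Cha09, Theorem 2.2]. Let $\Phi$ be a $C^2$ function of a standard Gaussian vector, with finite fourth moment. Its total variation distance from the normal law with the same mean and variance is at most
$$2\sqrt5\,\big(\mathbb E\|\nabla\Phi\|^4\big)^{1/4}\big(\mathbb E\|\nabla^2\Phi\|^4\big)^{1/4}\big/\operatorname{Var}\Phi .$$

Fix an $r$-dimensional subspace $F\subset\mathbb R^n$ with projection $\Pi$. It will be the span of the noisy label vectors. Assume that it is *flat*, meaning that $\Pi_{ss}\le C_0/n$ for all $s$, with $C_0$ fixed. All estimates are uniform in such $F$.

For $S\succ0$, let $B$ have $m-r$ independent $N(0,S^{-1})$ columns, and let $\mathcal G_S$ be the law of $F+\operatorname{span}(B)$. Then $\mathcal U_F:=\mathcal G_I$ is the uniform law on $m$-dimensional subspaces containing $F$.

**Lemma 1.** *If $S=S(Z)\succ0$, then*
$$h(Z,E)\,\mathcal U_F(dE)=f(Z)\,\mathcal G_S(dE),\qquad f(Z):=\det(U_F^\top SU_F)^{-(n-m)/2}.$$

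*Proof.* Write $S$ in blocks along $F\oplus F^\perp$, and let $R=S_{22}-S_{21}S_{11}^{-1}S_{12}$. The projection of a column of $B$ onto $F^\perp$ has law $N(0,R^{-1})$. If $U$ is an orthonormal basis of $E\cap F^\perp$, then
$$\det S=\det S_{11}\det R,\qquad \det(U_E^\top SU_E)=\det S_{11}\det(U^\top RU).$$
Substitute these in $h$, and apply Fact 1 with $N=n-r$ and $q=m-r$. ∎

Set $\theta=\lambda\sqrt n\,\Pi$, whose entries are $O(n^{-1/2})$, and $\Delta=U_F^\top ZU_F/\sqrt n-\lambda I$. Define
$$\mathcal R=\{Z:\ \|Z\|\le(2+\delta)\sqrt n,\ \|\Delta\|\le\delta\},$$
and define $\mathcal R^\circ$ in the same way with $\delta/2$ in place of $\delta$. On $\mathcal R$ we have $6\delta I\preceq S\preceq5I$.

Since $U_F^\top SU_F=(1-\alpha)I-\lambda\Delta$, for $\|\Delta\|\le\delta$ we can write
$$f(Z)=c'e^{\langle\theta,Z\rangle/2}\rho,\qquad \log\rho=\frac{n-m}{2}\sum_i\big(-\log(1-y_i)-y_i\big).$$
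Here $c'$ does not depend on $Z$, and the $y_i$ are the eigenvalues of $\lambda\Delta/(1-\alpha)$. From $0\le-\log(1-y)-y\le y^2/(2(1-|y|))$ we get
$$0\le\log\rho\le\frac{\lambda^2}{1-2\delta}\cdot\frac{n\|\Delta\|_F^2}{4},\qquad\text{where }\ \frac{\lambda^2}{1-2\delta}<1. \tag{1}$$

A *base measure* $\beta$ is a law on symmetric matrices with independent entries on and above the diagonal. Its diagonal entries are $N(0,2)$, and each other entry has law $\gamma$, $\gamma_n$ or $\nu$. Let $P_\beta$ be the probability law proportional to $e^{\langle\theta,Z\rangle/2}\beta(dZ)$. It is again a product law, and $P_{\mathrm{GOE}}$ is the law of $\theta+W$. Define the finite measure
$$M_\beta(dZ,dE)=c^{-1}\,\mathbb 1_{\mathcal R}(Z)\,h(Z,E)\,\beta(dZ)\,\mathcal U_F(dE),\qquad c=c'\,\mathbb E_{\mathrm{GOE}}\,e^{\langle\theta,Z\rangle/2}.$$
The constant $c$ is the same for all $\beta$.

**Lemma 2.** *Uniformly over base measures:*

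*(a) $M_\beta=(1+O(1/n))\,\mathbb 1_{\mathcal R}\,\rho\,P_\beta(dZ)\,\mathcal G_S(dE)$.*

*(b) $P_\beta(\mathcal R^\circ)=1-n^{-\omega(1)}$.*

*(c) For some fixed $\varepsilon_0>0$ and every event $\mathcal E$, we have $M_\beta(Z\in\mathcal E)\le C\,P_\beta(\mathcal E)^{\varepsilon_0}$.*

*Proof.* Let $\Lambda$ be the logarithmic moment generating function of $\gamma$, $\gamma_n$ or $\nu$. For $|u|\le C/\sqrt n$, moment matching gives
$$\Lambda(u)=u^2/2+O(n^{-3}),\qquad\Lambda'(u)=u+O(n^{-5/2}),\qquad\Lambda''(u)=1+O(n^{-2}). \tag{2}$$
There are fewer than $n^2$ entries, so the normalizing constant of $P_\beta$ is within a factor $1+O(1/n)$ of its GOE value. With Lemma 1, this proves (a).

Let $\Gamma$ be a symmetric $r\times r$ matrix of bounded norm. By flatness, the entries of $\sqrt n\,U_F\Gamma U_F^\top$ are $O(n^{-1/2})$. So (2) also allows us to compare the following expectation with its Gaussian value:
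$$\mathbb E_{P_\beta}\,e^{n\langle\Gamma,\Delta\rangle/2}=(1+O(1/n))\,e^{n\|\Gamma\|_F^2/4}.$$
Chernoff's bound and a finite net of directions give, for each fixed $\varepsilon>0$,
$$P_\beta(\|\Delta\|_F\ge u)\le C_\varepsilon\, e^{-(1-\varepsilon)nu^2/4}\qquad(0\le u\le\sqrt r). \tag{3}$$
By (1) and (3), $\mathbb E_{P_\beta}[\mathbb 1_{\mathcal R}\,\rho^{q}]\le C$ for some fixed $q>1$. Hölder's inequality proves (c).

For (b), the condition on $\Delta$ follows from (3). Center and rescale the non-Gaussian entries, which are bounded by $\log n$. By (2), this writes $Z=\theta+W+W'$, where $W$ satisfies the assumptions of Fact 2 and $\|W'\|_F=o(1)$. Fact 2 gives the condition on $\|Z\|$. ∎

### 5.2 Planting

**Proposition 1.** *Plant can be implemented in expected polynomial time. If $E\sim\mathcal U_F$, the joint law $Q_0$ of $(Z,E)$ satisfies $Q_0\le2M_{\mathrm{GOE}}$. In particular, the law of $Z$ is contiguous to $P_{\mathrm{GOE}}$.*

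*Proof.* The GOE, the weight $h$ and the set $\mathcal W$ are invariant under simultaneous rotation of $Z$ and $E$. Hence the normalizing constant in Plant does not depend on $E$. Also, $(Z,E)\in\mathcal W$ and $F\subset E$ imply $Z\in\mathcal R$. Therefore
$$Q_0=M_{\mathrm{GOE}}\,\mathbb 1_{\mathcal W}\big/M_{\mathrm{GOE}}(\mathcal W).$$
Since $\rho\ge1$, the bound on $Q_0$ follows once we show that $\mathcal W$ has probability $1-o(1)$ when $Z\sim P_{\mathrm{GOE}}$ and $E\sim\mathcal G_S$.

Under this law, $Z\in\mathcal R$ with high probability and $\Delta\to0$ in probability. By the semicircle law,
$$\frac1n\operatorname{tr}S^{-1}\to\int_{-2}^2\frac{\sqrt{4-x^2}}{2\pi\,(1+\lambda^2-\lambda x)}\,dx=1 .$$
Since $m=o(n)$, Gaussian concentration shows that $B^\top B/n$ and $B^\top SB/n$ are both $I+o(1)$ in operator norm. It also shows that $U_F^\top B$ and $U_F^\top SB$ have norm $O(\sqrt m)$. Thus the basis $T=(U_F,\,B/\sqrt n)$ of $E$ satisfies
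$$T^\top T=I+o(1),\qquad T^\top ST=I+o(1).$$
It follows that $U_E^\top SU_E=I+o(1)$, that is, $U_E^\top ZU_E/\sqrt n=\lambda I+o(1)$. So $\mathcal W$ holds with high probability. Contiguity follows from Lemma 2(c).

To implement Plant, let $F'$ be the span of the first $r$ coordinate vectors, and proceed as follows.

1. Draw $\Delta$ from the density proportional to $e^{-n\|\Delta\|_F^2/4}\rho$ on $\{\|\Delta\|\le\delta\}$. By (1), this function lies between $e^{-n\|\Delta\|_F^2/4}$ and $1$. The dimension is fixed, so rejection from the uniform law takes polynomial time.
2. Let $Z'$ be a GOE matrix whose top-left block is replaced by $\sqrt n(\lambda I+\Delta)$. Restart if $\|Z'\|>(2+\delta)\sqrt n$.
3. Draw $E'=F'+\operatorname{span}(B)$, where the columns of $B$ have law $N(0,S(Z')^{-1})$. Restart unless $(Z',E')\in\mathcal W$.

By rotation invariance and the preceding estimates, each trial is accepted with probability bounded below. Lemma 1 does not use flatness. It shows that the accepted $Z'$, given $E'$, has the law required by Plant for $E'$. Finally, choose an orthogonal matrix $O$, depending only on $E$ and $E'$, such that $OE'=E$. Return $OZ'O^\top$. ∎

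### 5.3 Rounding

In this section $\ell$ is a fixed constant, and
$$1\le n\alpha^3=m^3/n^2\le\ell .$$
For a set $J$ of off-diagonal pairs, let $\beta_J$ be the base measure with law $\nu$ on $J$ and law $\gamma_n$ on the other pairs. Write $M_J=M_{\beta_J}$. Let $P_\nu$ denote $P_{\beta_J}$ when $J$ contains all pairs.

**Proposition 2.** *If $E\sim\mathcal U_F$, the law of $Z$ after Round is contiguous to $P_\nu$.*

For an atom $y_0$ of $\nu$, define the linear functional
$$\mathcal L\varphi=\int\varphi(y-y_0)\,(\nu-\gamma_n)(dy).$$

**Lemma 3.** *If $\varphi$ is analytic on the disc $|u|\le R$, where $4\log n\le R\le n$, then $|\mathcal L\varphi|\le CR^{-6}\sup_{|u|\le R}|\varphi(u)|$.*

*Proof.* The $j$th Taylor coefficient of $\varphi$ is at most $R^{-j}\sup|\varphi|$ in absolute value. For $j\le5$, moment matching gives $|\mathcal Lu^j|\le n^{-\omega(1)}$. For $j\ge6$, we have $|\mathcal Lu^j|\le C(2\log n)^{j-6}$, because both laws have bounded sixth moments and $|y-y_0|\le2\log n$. Sum over $j$. ∎

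The next lemma is the main estimate. Put $w_t=\alpha^3/\sqrt t$.

**Lemma 4.** *Fix $J$ with $|J|=t\ge1$, and fix $Z\in\mathcal R$ such that $Z_e$ is an atom of $\nu$ for each $e\in J$. Let $E\sim\mathcal G_S$, and set*
$$D_e=\frac{\mathfrak d_e}{h(Z,E)},\qquad \bar D=\frac1t\sum_{e\in J}D_e .$$
*Then, uniformly in $J$ and $Z$:*

*(a) $\mathbb ED_e^4\le Cn^{-4}$ for each $e\in J$.*

*(b) $\mathbb E|\bar D|\le Cw_t$.*

*(c) If $t\ge n^{3/2}$, then for each fixed $K>0$,*
$$\mathbb E\big(|\bar D|-Kw_t\big)_+\le w_t\big(Ce^{-K^2/C}+o(1)\big),$$
*where $C$ does not depend on $K$.*

*Proof.* Write $\Sigma=S^{-1}$, $\eta=\lambda/\sqrt n$ and $m'=m-r$. For a pair $e=\{i,j\}$, let $N_e$ be the matrix with ones at $(i,j)$ and $(j,i)$ and zeros elsewhere. Let $\mathcal L_e$ be $\mathcal L$ with $y_0=Z_e$.

*Step 1: passing to Gaussian columns.* Adding $uN_e$ to $Z$ changes $S$ to $S-\eta uN_e$. It multiplies $f$ by
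$$\varphi_e(u)=\det\big(I-\eta u\,(U_F^\top SU_F)^{-1}U_F^\top N_eU_F\big)^{-(n-m)/2}.$$
By flatness, $\|U_F^\top N_eU_F\|\le C/n$. So $\varphi_e$ is analytic and bounded by $C$ for $|u|\le\sqrt n$. The same change multiplies the density of $B$ by
$$L_e(u)=\det(I-\eta u\Sigma N_e)^{m'/2}\exp\big(\eta u\,(BB^\top)_{ij}\big).$$
The subspace $E$ is a function of $B$, so Lemma 1 gives
$$\frac{h(Z+uN_e,E)}{h(Z,E)}=\mathbb E[\varphi_e(u)L_e(u)\mid E].$$
Consequently
$$D_e=\mathbb E[\Psi_e\mid E],\qquad\text{where }\ \Psi_e=\mathcal L_e(\varphi_eL_e).$$
By Jensen's inequality, it suffices to prove (a)–(c) with $\Psi_e$ in place of $D_e$.

*Step 2: one pair.* Let $\xi_e=\lambda\big((BB^\top)_{ij}-m'\Sigma_{ij}\big)/\sqrt m$. This is a normalized sum of independent centered subexponential variables. So $\mathbb Ee^{q|\xi_e|}\le C_q$ for each fixed $q$ and all large $n$. We have
$$L_e(u)=\exp\Big(u\sqrt\alpha\,\xi_e+\frac{m'}2\big[\log\det(I-\eta u\Sigma N_e)+\eta u\operatorname{tr}(\Sigma N_e)\big]\Big).$$
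The term in square brackets is $O(|u|^2/n)$. Apply Lemma 3 with $R=\alpha^{-1/2}$ to $\varphi_eL_e$ and to its first two derivatives in $\xi_e$. This gives $\Psi_e=\alpha^3\psi_e(\xi_e)$ for a deterministic smooth function $\psi_e$ satisfying
$$|\psi_e(x)|+|\psi_e'(x)|+|\psi_e''(x)|\le Ce^{|x|}. \tag{4}$$
Since $\alpha^3\le\ell/n$, this proves (a).

Moreover $\mathbb EL_e(u)=1$. So Lemma 3 with $R=\sqrt n$ gives
$$|\mathbb E\Psi_e|=|\mathcal L_e\varphi_e|\le Cn^{-3}=o(w_t). \tag{5}$$

*Step 3: covariances.* Let $e=\{i,j\}$ and $e'=\{i',j'\}$ belong to $J$, with $e=e'$ allowed. Put $P=\eta u\Sigma N_e$ and $P'=\eta u'\Sigma N_{e'}$. A Gaussian integral gives $\mathbb E[L_e(u)L_{e'}(u')]=e^{g(u,u')}$, where
$$g=\frac{m'}2\log\frac{\det(I-P)\det(I-P')}{\det(I-P-P')}=\frac{m'}2\sum_{q\ge2}\frac{\operatorname{tr}(P+P')^q-\operatorname{tr}P^q-\operatorname{tr}P'^q}{q}.$$
Therefore
$$\operatorname{Cov}(\Psi_e,\Psi_{e'})=(\mathcal L_e\otimes\mathcal L_{e'})\big[\varphi_e(u)\varphi_{e'}(u')(e^{g}-1)\big].$$
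Define
$$a_{ee'}=|\Sigma_{ii'}\Sigma_{jj'}|+|\Sigma_{ij'}\Sigma_{ji'}|,\qquad b_{ee'}=\max_{v\in e,\,v'\in e'}|\Sigma_{vv'}|^2 .$$
The $q=2$ term of $g$ is at most $\alpha|uu'|\,a_{ee'}$ in absolute value. Every other term is a sum of traces of words containing both $P$ and $P'$. Read cyclically, such a word switches between the two letters at least twice. Each switch contributes an entry of $\Sigma$ with one index in $e$ and the other in $e'$. Hence, for $|u|,|u'|\le R\le\sqrt n/C$,
$$|g|\le C\big(\alpha\,a_{ee'}R^2+\alpha\, n^{-1/2}\,b_{ee'}R^3\big).$$
Choose $R$ by
$$R^{-1}=C\Big((\alpha\,a_{ee'})^{1/2}+(\alpha\, n^{-1/2}b_{ee'})^{1/3}+n^{-1/2}\Big).$$
Then $|g|\le C$ on the bidisc of radius $R$, and $R\ge\alpha^{-1/2}/C\ge4\log n$. Applying Lemma 3 in each variable gives
$$|\operatorname{Cov}(\Psi_e,\Psi_{e'})|\le CR^{-12}\le C\big(\alpha^6a_{ee'}^6+\alpha^4n^{-2}b_{ee'}^4+n^{-6}\big).$$
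The rows of $\Sigma$ have bounded Euclidean norm. So $a_{ee'}$ and $b_{ee'}$ are bounded, $\sum_{e'}a_{ee'}^2\le C$, and $\sum_{e'}b_{ee'}\le Cn$. Using $\alpha\ge n^{-1/3}$, we obtain
$$\sum_{e'\in J}|\operatorname{Cov}(\Psi_e,\Psi_{e'})|\le C\big(\alpha^6+\alpha^4/n+n^{-4}\big)\le C\alpha^6 .$$
Thus $\Phi:=\sum_{e\in J}\psi_e(\xi_e)$ has variance at most $Ct$. Since $t^{-1}\sum_{e\in J}\Psi_e=w_t\Phi/\sqrt t$, this and (5) prove (b).

*Step 4: Gaussian tails.* Regard $\Phi$ as a function of $B$. Let $G$ be the symmetric matrix with entries $\psi_e'(\xi_e)$ on $J$ and zeros elsewhere. Then $\nabla\Phi=\lambda GB/\sqrt m$. For a direction $\dot B$,
$$\nabla^2\Phi[\dot B,\dot B]=\frac{\lambda}{\sqrt m}\operatorname{tr}(\dot B^\top G\dot B)+\frac{\lambda^2}{m}\sum_{e\in J}\psi_e''(\xi_e)\,\big(B\dot B^\top+\dot BB^\top\big)_e^2 .$$
Consequently
$$\|\nabla\Phi\|\le\frac{\|G\|_F\|B\|}{\sqrt m},\qquad \|\nabla^2\Phi\|\le\frac{\|G\|_F}{\sqrt m}+\frac{2\|B\|^2}{m}\max_{e\in J}|\psi_e''(\xi_e)| .$$
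By (4), in every fixed $L^q$ norm we have $\|G\|_F=O(\sqrt t)$ and $\max_e|\psi''_e(\xi_e)|\le n^{o(1)}$. Also $\|B\|=O(\sqrt n)$ in these norms. Writing $B$ as $\Sigma^{1/2}$ times a standard Gaussian matrix changes the derivative bounds only by constants. For $t\ge n^{3/2}$, the numerator in Fact 3 is therefore at most
$$C\sqrt{\frac{tn}{m}}\Big(\sqrt{\frac tm}+\frac{n^{1+o(1)}}{m}\Big)\le C\,t\,n^{-1/6}.$$

Let $\Phi_0=(\Phi-\mathbb E\Phi)/\sqrt t$, and let $v^2\le C$ be its variance. If $v\le n^{-1/24}$, then $\mathbb E|\Phi_0|=o(1)$. Otherwise, Fact 3 couples $\Phi_0$ to a $N(0,v^2)$ variable so that they differ with probability $O(n^{-1/12})$. By Cauchy–Schwarz, that event contributes $o(1)$ to $\mathbb E|\Phi_0|$. In both cases,
$$\mathbb E(|\Phi_0|-K)_+\le Ce^{-K^2/C}+o(1).$$
With (5), this proves (c). ∎

*Proof of Proposition 2.* Record in the state the set $J$ of pairs already visited. Let $Q_t$ be the law of $(J,Z,E)$ after $t$ steps, and let $\mathsf K_t$ be the kernel of step $t$. Let $\bar M_t$ be the measure under which $J$ is uniform among sets of size $t$ and $(Z,E)$ is weighted by $M_J$.

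Restricted to $[-\log n,\log n]$, the measure $\gamma$ is at most $\gamma_n$. So Proposition 1 and Lemma 2(c) give
$$Q_0\le2\bar M_0+R_0,$$
where $R_0$ is a nonnegative measure of mass $n^{-\omega(1)}$.

Consider the update of a pair $e\in J$, applied to $M_{J\setminus e}$. By Lemma 2(b,c), the part of this measure outside $\mathcal R^\circ$ has mass $n^{-\omega(1)}$. For the remaining part, fix $E$ and all entries other than $e$. Changing the entry at $e$ within $[-\log n,\log n]$ keeps the matrix in $\mathcal R$, where $S\succeq\delta I$.

Up to a factor that does not depend on this entry, the incoming mass is at most $\int H\,d\gamma_n$. The normalizing sum of the update satisfies
$$\int(H-\mathfrak d_e)_+\,d\nu\ \ge\ \int(H-\mathfrak d_e)\,d\nu=\int H\,d\gamma_n .$$
So the outgoing measure is at most $(H(y)-\mathfrak d_e)_+\,\nu(dy)$, up to the same factor. In other words, the image of $M_{J\setminus e}$ is at most $(1-D_e)_+M_J$, plus a measure of mass $n^{-\omega(1)}$.

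Given $J$, the last visited pair is uniform in $J$. Averaging over it, and using $(1-D)_+\le1-D+D^4$, gives
$$\bar M_{t-1}\mathsf K_t\le\Big(1-\bar D+\frac1t\sum_{e\in J}D_e^4\Big)\bar M_t+\big(\text{mass }n^{-\omega(1)}\big).$$

Fix $K>0$, and bound $-\bar D$ by $Kw_t+(|\bar D|-Kw_t)_+$. By Lemma 2, $\bar M_t$ has bounded total mass, and under it $E$ has conditional law $\mathcal G_S$ given $(J,Z)$. Lemma 4 therefore yields
$$\bar M_{t-1}\mathsf K_t\le(1+Kw_t)\,\bar M_t+R_t, \tag{6}$$
where $R_t$ is a nonnegative measure with mass
$$|R_t|\le\begin{cases}Cw_t, & t<n^{3/2},\\[2pt] w_t\big(Ce^{-K^2/C}+o(1)\big), & t\ge n^{3/2}.\end{cases}$$
Here the terms of order $n^{-4}$ have been absorbed, using $w_t\ge n^{-2}$.

Let $t_*=\binom n2$. We have
$$\sum_{t\le t_*}w_t\le2n\alpha^3\le2\ell,\qquad\sum_{t<n^{3/2}}w_t\le2\ell\, n^{-1/4}.$$
Markov kernels preserve order and total mass. Iterating (6) thus gives, for every event $\mathcal E$,
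$$Q_{t_*}(Z\in\mathcal E)\le2e^{2K\ell}\Big(\bar M_{t_*}(Z\in\mathcal E)+C\ell\,e^{-K^2/C}+o(1)\Big).$$
If $P_\nu(\mathcal E_n)\to0$, then $\bar M_{t_*}(Z\in\mathcal E_n)\to0$ by Lemma 2(c). Hence
$$\limsup_{n\to\infty} Q_{t_*}(Z\in\mathcal E_n)\le C\ell\,e^{2K\ell-K^2/C}.$$
Letting $K\to\infty$ completes the proof. ∎

### 5.4 Proofs of the main results

We begin with three observations shared by both theorems. Assume $n\le m^{3/2}$, so that $\sigma\le n^{-1/2}$.

*The subspace.* Let $\tilde X$ have rows $\sqrt{1-\sigma^2}\,x_s+\sigma\zeta_s$, and let $F$ be its column space. Complete $V$ to an orthogonal matrix $(V,V_\perp)$. Then $AV=\tilde X$, and $AV_\perp$ is a standard Gaussian matrix independent of $(X,\tilde X)$. So, given $(X,\tilde X)$, the subspace $E$ has law $\mathcal U_F$.

The rows of $\tilde X$ are bounded with high probability. Moreover $\|\tilde X-X\|_F=O_{\mathbb P}(1)$ and $\tilde X^\top\tilde X/n=I+O_{\mathbb P}(n^{-1/2})$. Since $\Pi=\tilde X(\tilde X^\top\tilde X)^{-1}\tilde X^\top$, the subspace $F$ is flat with high probability, and
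$$\big\|\theta-\lambda XX^\top/\sqrt n\big\|_F=O_{\mathbb P}(1). \tag{7}$$

*Transferring success.* Consider two product laws, either Gaussian with the same variances or Bernoulli with parameters bounded away from $0$ and $1$. If their mean vectors are at bounded Euclidean distance, then their $\chi^2$ divergence is bounded, so they are mutually contiguous.

Suppose that the reduction's output is conditionally contiguous to the target model along every sequence $(X,\tilde X)$ for which $F$ is flat and the norm in (7) is bounded. For any $\varepsilon'>0$, there are sets of pairs $(X,\tilde X)$, of probability at least $1-\varepsilon'-o(1)$, on which:

- $F$ is flat;
- the norm in (7) is at most a constant depending on $\varepsilon'$;
- the detection algorithm's conditional failure probability under the target model tends to zero uniformly.

Contiguity applies along every sequence chosen from these sets. So the conditional failure probability on the reduction's output also tends to zero uniformly on them. Since $\varepsilon'$ is arbitrary, the algorithm detects on that output with probability $1-o(1)$.

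*Decoding.* Suppose that $\|X^\top y\|\ge\varepsilon\sqrt n\,\|y\|$. With high probability $\|A\|\le3\sqrt n$ and $\|\tilde X-X\|=o(\sqrt n)$. Since $V^\top A^\top y=\tilde X^\top y$, we get
$$\frac{\|V^\top A^\top y\|}{\|A^\top y\|}\ge\frac{\varepsilon-o(1)}{3}.$$
So Decode learns the mixture.

A negative signal strength is obtained by negating $Z$ before it is passed on or thresholded. We may therefore take the signal strength of the target model, which we call $\lambda_0$, to be positive.

*Proof of Theorem 2.* Use $n=\min(N,\lfloor m^{3/2}\rfloor)$ samples, so that $m=o(n)$.

For the Wigner model, run Plant with $\lambda=\lambda_0$. By Proposition 1, the output is contiguous to the law of $\theta+W$. By (7), that law is contiguous to the conditional law of $\mathrm{Wig}(n,\pi,\lambda_0)$ given $X$.

For the graph, run Plant with $\lambda=\lambda_0/\sqrt{\kappa_p}<1$, and keep the pairs with $Z_e>t_p$. Under $P_{\mathrm{GOE}}$, these edges are independent with probabilities
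$$p+\phi(t_p)\theta_e+O(1/n).$$
We have $\lambda\phi(t_p)=\lambda_0\sqrt{p(1-p)}$. So by (7), this vector of probabilities is at bounded Euclidean distance from that of $\mathrm{SBM}(n,\pi,p,\lambda_0)$.

In both cases, the three observations finish the proof. ∎

*Proof of Theorem 1.* Choose $\tau$ so small that $\mu>\lambda_0$, and set $\lambda=\lambda_0/\mu<1$. Fix an integer $j\ge1$, and use $n=\lfloor m^{3/2}/j\rfloor$ samples. Then $1\le m^3/n^2\le2j^2$ for large $m$, so Proposition 2 applies.

Run Plant and Round, and keep the pairs with $Z_e>0$. Under $P_\nu$, these edges are independent with probabilities
$$\tfrac12+\tfrac12\mu\,\theta_e+O(n^{-3/2}).$$
By (7), this law is contiguous to the conditional law of $\mathrm{SBM}(n,\pi,1/2,\lambda_0)$ given $X$. So, for each fixed $j$, the reduction learns the mixture with probability $1-o(1)$.

The algorithm, its polynomial running time bound and the constant in its guarantee do not depend on $j$. We can therefore let $j=j(m)\to\infty$ slowly enough that the success probability still tends to one. This gives $N=o(m^{3/2})$. ∎

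Corollary 1 is the case $\pi=\pi_k$.

*Proof of Corollary 2.* Hardness is Theorem 2. For the inefficient algorithm, output the set of $\lfloor n/k\rfloor$ vertices that spans the most edges, or the fewest if $\lambda<0$.

Given the labels, a set of this size with indicator $y$ spans in expectation
$$p\binom{\lfloor n/k\rfloor}{2}+\frac\lambda2\sqrt{\frac{p(1-p)}n}\;\|X^\top y\|^2+O(\sqrt n)$$
edges. There are at most $(ek)^{n/k}$ such sets. By Hoeffding's inequality and a union bound, with high probability every one of these edge counts is within $Cn^{3/2}k^{-3/2}\sqrt{\log k}$ of its expectation, where $C$ is an absolute constant.

A set of this size inside the largest community has $\|X^\top y\|^2=(1-o(1))(k-1)n^2/k^2$. If $\lambda^2>C_p(\log k)/k$ with $C_p$ large enough, the optimal set therefore has at least half this value of $\|X^\top y\|^2$. So it detects. ∎
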